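\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ima}{\mathbf i}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}.}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The first Betti number of symplectic four-manifolds]{Donaldson invariants and the first Betti number of symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A symplectic $4$-manifold which is not a blow-up of a ruled surface is expected to satisfy $\chi+\sigma\geq 0$, that is, $b_1\leq b^++1$. We prove this for symplectically aspherical manifolds with good fundamental group, and whenever the symplectic class is a sum of products of one-dimensional classes. For every minimal $(X,\omega)$ with $[\omega]$ integral which is neither rational nor ruled, we prove $\chi+\sigma\geq-\frac43K\cdot[\omega]$. The proofs use the Donaldson invariants of manifolds with $b_1>0$.
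\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to bound the first Betti number of a symplectic $4$-manifold by means of Donaldson invariants. Mu\~noz \cite{M3} showed that basic classes exist for all $4$-manifolds with $b^+>1$. The price is that the structure theorem of Kronheimer and Mrowka \cite{KM1} acquires polynomial coefficients, which record the failure of simple type and the action of $H_1$. We remove these coefficients in the situation we need, and then play the resulting formula against the positivity of the instanton number.

Manifolds are smooth, connected and oriented, and they are closed unless stated otherwise. We identify $H_2(X)$ with $H^2(X)$. For $b^+>1$ and $w\in H^2(X;\ZZ)$, the Donaldson invariant \cite{KM1} is a linear map
$$
D^w_X:\A(X)=\Sym^*(H_0(X)\oplus H_2(X))\otimes\Lambda^*H_1(X)\to\CC,
$$
where $H_i(X)$ has degree $4-i$. Let $x$ be the class of a point and put
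$$
\DD^w_X(th)=D^w_X\big((1+\tfrac x2)e^{th}\big),\qquad h\in H_2(X).
$$

A K\"ahler surface which is not birationally ruled has $\chi\geq0$ and $\chi+\sigma=4\chi(\mathcal O)\geq0$, by the theorems of Castelnuovo and de Franchis. Gompf \cite{Go} asked whether the first inequality holds for symplectic $4$-manifolds other than blow-ups of ruled surfaces, and a positive answer is now known as Gompf's conjecture. Let $(X,\omega)$ be minimal and neither rational nor ruled, with canonical class $K$. By the work of Taubes \cite{Ta} and Liu \cite{Liu},
\begin{equation}\label{eqn:TL}
K^2=2\chi+3\sigma\geq0,\qquad K\cdot[\omega]\geq0 .
\end{equation}
Since $3(\chi+\sigma)=\chi+K^2$, Gompf's conjecture implies
\begin{equation}\label{eqn:goal}
\chi+\sigma\geq0,\qquad\text{equivalently}\qquad b_1\leq b^++1,
\end{equation}
and the two are equivalent when $K^2=0$. If $\sigma\leq0$, both follow from \eqref{eqn:TL}. Bauer \cite{Ba} and Li \cite{Li} proved both when $K$ is torsion. As far as we know, \eqref{eqn:goal} has remained open for positive signature and non-torsion $K$, outside of manifolds with extra structure such as a K\"ahler metric or a fibration.

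\begin{defn}
A class in $H^2(X;\RR)$ is {\bf integral} if it comes from $H^2(X;\ZZ)$. It is {\bf virtually divisible by $n$} if its pull-back to some finite cover of $X$ is $n$ times an integral class. A symplectic manifold $(X,\omega)$ is {\bf symplectically aspherical} if $[\omega]$ vanishes on $\pi_2(X)$.
\end{defn}

We have two main results.

\begin{thm}\label{thm:ineq}
Let $(X,\omega)$ be a minimal symplectic $4$-manifold which is neither rational nor ruled. If $[\omega]$ is virtually divisible by $n\geq1$, then
$$
\chi+\sigma\geq-\frac{4}{3n}\,K\cdot[\omega].
$$
In particular, \eqref{eqn:goal} holds as soon as $3n>K\cdot[\omega]$.
\end{thm}

The case $n=1$ applies to every integral symplectic class, and for torsion $K$ it recovers the inequality of Bauer and Li. The sharp inequality is obtained by letting $n$ grow.

Recall that a group $\pi$ is good in the sense of Serre \cite{Se} if $\pi$ and its profinite completion have the same cohomology with finite coefficients. Finitely generated free groups, surface groups and virtually polycyclic groups are good, and so are their iterated extensions (see \cite{Se,GJZ}). We only use one consequence of goodness: every class in $H^2(\pi;\ZZ/n\ZZ)$ vanishes on a subgroup of finite index.

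\begin{thm}\label{thm:sharp}
Let $(X,\omega)$ be a symplectic $4$-manifold. Assume one of the following.
\begin{enumerate}
\item[(a)] $(X,\omega)$ is symplectically aspherical and $\pi_1(X)$ is good.
\item[(b)] On some finite cover, $[\omega]$ is a sum of products of classes in $H^1(\,\cdot\,;\RR)$.
\end{enumerate}
Then $\chi+\sigma\geq0$.
\end{thm}

Equality holds for $T^2\times\Sigma_g$, $g\geq 1$. Case (b) is a symplectic counterpart of the inequality $\chi(K_X)\geq0$ which generic vanishing gives for varieties of maximal Albanese dimension \cite{GL}.

\begin{cor}\label{cor:gompf}
In the situation of theorem \ref{thm:sharp} we have $\chi\geq-K^2$. If $K^2=0$, then $X$ satisfies Gompf's conjecture $\chi\geq0$ and the Bogomolov--Miyaoka--Yau inequality $K^2\leq3\chi$.
\end{cor}

\begin{rem}
We do not prove \eqref{eqn:goal} for all symplectic manifolds. If $\omega$ has non-zero area on a sphere, then $n$ is bounded, and theorem \ref{thm:ineq} may leave an error term. Nor do we obtain $\chi\geq0$ when $K^2>0$.
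\end{rem}

A counterexample to \eqref{eqn:goal} would have $b_1>0$ and $\sigma>0$. For such manifolds we prove the following, with no symplectic hypothesis.

\begin{thm}\label{thm:simple}
Let $X$ be a $4$-manifold with $b^+>1$, $b_1>0$ and $\sigma>0$, and let $w\in H^2(X;\ZZ)$.
\begin{enumerate}
\item[(i)] $D^w_X((x^2-4)z)=0$ for all $z\in\Sym^*(H_0(X)\oplus H_2(X))$.
\item[(ii)] If $\delta\in H_1(X)$ is Poincar\'e dual to $a\cup h$, with $a\in H^1(X)$ and $h\in H^2(X)$, then $D^w_X(\delta z)=0$ for all $z\in\A(X)$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:ineq} comes from estimating the order of vanishing of $\DD^0_X(t[\omega])$ at $t=0$ in two ways. If $\chi+\sigma<0$, the invariants of low degree would count instantons of negative energy, so the order is large. On the other hand, theorem \ref{thm:simple} and a Lefschetz pencil show that the series is a Gaussian times a non-zero sum of at most $K\cdot[\omega]+1$ exponentials. Theorem \ref{thm:simple} is proved by cutting $X$ along a non-separating hypersurface. The invariants then become traces, and a trace does not see a nilpotent operator which commutes with the map being traced. No relation between Donaldson and Seiberg--Witten invariants is used.

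Several ingredients have earlier sources. Deriving geography from an order of vanishing recalls the work of Mari\~no, Moore and Peradze \cite{MMP}. Passing to covers on which a polarization becomes divisible is Pardini's device for the Severi inequality \cite{Pa}. Lefschetz numbers of self-cobordisms appear in \cite{RS,KM2,LR}, and the chain complex we use is the Fukaya--Floer complex \cite{BD2,M2}. Non-vanishing for symplectic manifolds with $b_1=0$ is due to Sivek \cite{Si}. Our proof for arbitrary $b_1$ uses the exact triangle in the manner of Baldwin and Sivek \cite{BS}.

Section \ref{sec:recall} collects the results that we quote. Section \ref{sec:trace} contains the proof of theorem \ref{thm:simple}, and section \ref{sec:sympl} those of theorems \ref{thm:ineq} and \ref{thm:sharp}.

\section{Donaldson invariants and Floer homology recalled}\label{sec:recall}

We use gauge transformations of determinant one throughout. The invariant $D^w_X$ is supported in degrees congruent to $-2w^2-\frac32(\chi+\sigma)$ modulo $8$, and up to sign it depends only on $w$ modulo $2$.

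Let $\tilde X=X\#\CPb$, with exceptional class $E$. The blow-up formula \cite{FS} says that, for $z\in\A(X)$,
\begin{equation}\label{eqn:blow}
D^w_{\tilde X}(ze^{tE})=D^w_X(zB(x,t)),\qquad D^{w+E}_{\tilde X}(ze^{tE})=D^w_X(zS(x,t)).
\end{equation}
Here $B=1+O(t)$ and $S=t+O(t^2)$ are universal elements of $\QQ[x][[t]]$, with
$$
B(2,t)=e^{-t^2/2}\cosh t,\qquad S(2,t)=e^{-t^2/2}\sinh t.
$$
In particular $D^w_X(z)=D^{w+E}_{\tilde X}(Ez)$, which serves as the definition when $w$ may carry flat connections.

\begin{thm}[{\cite[theorem 7.3]{M2}, \cite[theorem 6]{M3}}]\label{thm:munoz}
Let $b^+(X)>1$ and $w\in H^2(X;\ZZ)$. There is an $N$ such that $D^w_X((x^2-4)^Nz)=0$ for all $z\in\A(X)$. Moreover, there are finitely many integral lifts $K_i$ of $w_2(X)$ and polynomials $p_i,q_i$ such that
$$
D^w_X(e^{th+\lambda x})=e^{t^2h^2/2+2\lambda}\sum p_i(th,\lambda)e^{tK_i\cdot h}
+e^{-t^2h^2/2-2\lambda}\sum q_i(th,\lambda)e^{\ima tK_i\cdot h}.
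$$
\end{thm}

A class $w$ on a $3$-manifold $Y$ is called admissible if it is odd on some surface. All projectively flat connections are then irreducible. Let $I(Y)_w$ be the instanton homology with complex coefficients, which is relatively $\ZZ/8\ZZ$-graded \cite{D2}. A surface $F\subset Y$ and the point $x$ act on it by commuting operators, which we denote by the same letters. We need the following facts.

\begin{enumerate}
\item[(F1)] \cite[section 7]{KM2} If $F$ has genus $g\geq1$ and $w\cdot F$ is odd, then every joint eigenvalue of $(F,x)$ has the form $(2\ima^jr,(-1)^j2)$ with $0\leq r\leq g-1$. If $Y=F\times S^1$, $g\geq2$ and $w$ is dual to $S^1$, the generalized eigenspace of $(2g-2,2)$ is one-dimensional.

\item[(F2)] \cite{M1}, \cite[theorem 5.9]{M2} Let $HF_g$ be the quotient of $I(F\times S^1)_w$ by its natural involution of degree $4$. The relative invariants of $F\times D^2$ identify $HF_g$ with an algebra $\A(F)/J$, where the ideal $J$ is invariant under $\mathrm{Sp}(2g,\ZZ)$. If $F\subset X$ has square zero and $w\cdot F$ is odd, then $D^w_X+D^{w+F}_X$ vanishes on the image of $J$. The quotient of $HF_g$ by the ideal generated by $x^2-4$ and $H_1(F)$ is the algebra of functions on the $2g-1$ reduced points
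\begin{equation}\label{eqn:points}
(F,x)=(2r,2),\ r\text{ odd};\qquad (F,x)=(2r\ima,-2),\ r\text{ even};\qquad |r|\leq g-1 .
\end{equation}

\item[(F3)] \cite{BD1,Sc} Let $c\subset Y$ be a framed knot, disjoint from a cycle dual to $w$ and from a surface $F$ with $w\cdot F$ odd. There is an exact triangle
$$
\cdots\to I(Y)_w\to I(Y_{-1}(c))_w\to I(Y_0(c))_{w'}\to I(Y)_w\to\cdots,
$$
where $w'$ agrees with $w$ away from $c$. The maps are induced by cobordisms and commute with $F$ and $x$. The first is induced by the trace of the surgery, with the product extension of $w$.
\end{enumerate}

Finally, the positivity of the instanton number enters in the following form.

\begin{lem}\label{lem:energy}
Let $b^+(X)>1$ and $\chi+\sigma\equiv0\pmod 4$. Then $D^w_X(z)=0$ for every homogeneous $z$ of even degree less than $-\frac32(\chi+\sigma)$.
\end{lem}

\begin{proof}
The number $D^{w+E}_{\tilde X}(Ez)$ is computed on a moduli space whose instanton number $\kappa$ satisfies $\deg z+2=8\kappa-\frac32(\chi+\sigma)$. The hypothesis gives $\kappa\leq0$. There are no instantons with $\kappa<0$. There are none with $\kappa=0$ either, since the bundle is non-trivial on a sphere and so has no flat connection.
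\end{proof}

\section{Manifolds with positive first Betti number}\label{sec:trace}

Theorem \ref{thm:simple} needs two preparations, one algebraic and one analytic. We write $\str$ for the supertrace on a free $\ZZ/2\ZZ$-graded module.

\begin{lem}\label{lem:alg}
Given $r$ and $N$, there is an integer $c$ with the following property. Let $R$ be a commutative $\QQ$-algebra with a derivation $f\mapsto f'$. Let $d,\Phi,u,H$ be $\ZZ/2\ZZ$-graded $r\times r$ matrices over $R$, with $d$ odd and $d^2=0$.
\begin{enumerate}
\item[(i)] If $\Phi$ is odd and $d\Phi+\Phi d=0$, then $\str(d'\Phi)^c=0$.
\item[(ii)] Suppose that $\Phi$ and $u$ are even and commute with $d$, that $H$ is odd, and that
$$
u\Phi-\Phi u=dH+Hd,\qquad \str(u^j(u^2-4)^N\Phi)=0\quad(0\leq j<r).
$$
Then $\str((u^2-4)\Phi)^c=0$ and $\str(u'\Phi-d'H)^c=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $R$ is a field. We show that the three supertraces vanish. The derivation extends to the algebraic closure, so we may take $R$ algebraically closed.

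An even change of basis replaces $d'$ and $u'$, up to conjugation, by $d'+[A,d]$ and $u'+[A,u]$ for some even matrix $A$. In the two cases we have, respectively,
\begin{align*}
\str([A,d]\Phi)&=\str(A(d\Phi+\Phi d))=0,\\
\str([A,u]\Phi-[A,d]H)&=\str(A(u\Phi-\Phi u-dH-Hd))=0 .
\end{align*}
So the supertraces do not depend on the basis. Choose a basis in which the entries of $d$ are $0$ or $1$. Then $d'=0$, which proves (i).

In (ii), $u'$ now commutes with $d$, so all the supertraces can be computed on homology. There $u$ and $\Phi$ induce commuting maps $\bar u$ and $\bar\Phi$, and $u'$ induces $\bar u'$. Let $\tau_\lambda$ be the supertrace of $\bar\Phi$ on the generalized $\lambda$-eigenspace of $\bar u$. A nilpotent map which commutes with $\bar\Phi$ has nilpotent product with it. Hence
$$
\str(P(u)\Phi)=\sum_\lambda P(\lambda)\tau_\lambda
$$
for every polynomial $P$. By the hypothesis and Vandermonde's determinant, $\tau_\lambda=0$ unless $\lambda=\pm2$. Thus $\str((u^2-4)\Phi)=0$. By the invariance above, we may also put $\bar u$ in Jordan form. Then $\bar u'$ is diagonal with entries $\lambda'$, and $\str(\bar u'\bar\Phi)=\sum\lambda'\tau_\lambda=0$.

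For general $R$, let $U$ be the differential $\QQ$-algebra generated by the matrix entries, subject to the stated relations and all their derivatives. In characteristic zero, the nilradical of $U$ is an intersection of prime differential ideals \cite{Ka}. By the case of a field, the supertraces lie in each of these ideals, so they are nilpotent in $U$. Since $U$ maps to $R$, the exponent depends only on $r$ and $N$.
\end{proof}

Now let $b^+(X)>1$, and let $Y\subset X$ be a connected non-separating hypersurface on which $w$ is admissible. Let $W$ be its complement, with two cylindrical ends. Assume that $w$ is odd on a sphere in $W$, so that neither $W$ nor $X$ carries a flat connection. Fix a holonomy perturbation on $Y$ with $r$ non-degenerate critical points. Any further perturbation needed for transversality will leave these unchanged. Choose the following cycles in general position:
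\begin{itemize}
\item surfaces $\Sigma_1,\ldots,\Sigma_M$ which meet the neck in products $\RR\times\delta_i$, with the $\delta_i\subset Y$ disjoint;
\item a loop $\gamma$ which crosses the neck once, along $\RR\times\{y_0\}$;
\item points and loops in $W$, representing a monomial $b\in\A(X)$.
\end{itemize}

We represent all the $\mu$-classes in the same way. To each cycle $Z$ we attach a neighbourhood $N_Z$ and two generic sections of the complexified universal adjoint bundle over $\mathcal B^*(N_Z)\times Z$. They are linearly dependent along a cycle of codimension $4$ dual to $-p_1$. A {\bf marking} of a connection $A$ on $Z$ is a point $y\in Z$ such that $(A,y)$ lies on this cycle. Counting markings with weight $\frac14$ represents $\mu(Z)$.

Along the neck, the neighbourhoods of $\gamma$ and the $\Sigma_i$ are products $\RR\times N_i$, $0\leq i\leq M$, with the $N_i\subset Y$ disjoint. We require the sections at level $s$ to depend only on the restriction of $A$ to $(s-1,s+1)\times N_i$, by a rule independent of $s$. They are joined to sections over the compact part of $W$ by a partition of unity, as in the proof of \cite[theorem 6]{Fr}. As usual, each neighbourhood is enlarged by a thin neighbourhood of a graph, so that all the connections in question restrict to irreducible ones. By general position, no point lies in the neighbourhoods of three surfaces, and the neighbourhood of a point or a loop meets no other.

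Put
$$
R=\QQ[t_1,\ldots,t_M]/(t_1^2,\ldots,t_M^2),\qquad e=\prod_i(1+t_i\Sigma_i).
$$
Let $C$ be the free $R$-module on the critical points, with its $\ZZ/2\ZZ$-grading. We define four endomorphisms of $C$ by counting isolated solutions. In each of them, the coefficient of $\prod_{i\in I}t_i$ counts solutions with one marking on each $\Sigma_i$, $i\in I$. On the cylinder $\RR\times Y$, this means a marking on $\RR\times\delta_i$.
\begin{itemize}
\item $d$ counts trajectories on $\RR\times Y$ modulo translation. It is the Fukaya--Floer differential \cite{BD2}, with one variable for each surface.
\item $u$ counts trajectories with a further marking at $(0,y_0)$.
\item $\Phi$ counts instantons on $W$ with further markings on the cycles of $b$.
\item $H$ is defined like $\Phi$, with one more marking on the line $\gamma\cap W$.
\end{itemize}
For $m\leq M$, give $R$ the derivation $f'=\sum_{i\leq m}t_i\,\partial f/\partial t_i$.

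\begin{prop}\label{prop:trace}
We have $d^2=0$, and $u$ and $\Phi$ commute with $d$ in the graded sense. If $\Phi$ is even, then $u\Phi-\Phi u=dH+Hd$. Moreover, there is a constant $\varepsilon$ such that
\begin{align}
D^w_X(x^jb\,e)&=\varepsilon\str(u^j\Phi),\label{eqn:a}\\
\sum_{i\leq m}t_iD^w_X(\delta_ib\,e)&=\pm\varepsilon\str(d'\Phi),\label{eqn:b}\\
\sum_{i\leq m}t_iD^w_X(\gamma\delta_ib\,e)&=\pm\varepsilon\str(u'\Phi-d'H).\label{eqn:c}
\end{align}
For reasons of parity, both sides of \eqref{eqn:a} and \eqref{eqn:c} vanish if $\Phi$ is odd, and both sides of \eqref{eqn:b} vanish if $\Phi$ is even.
\end{prop}

\begin{proof}
We use the compactness, transversality and gluing theorems for admissible bundles, as in \cite[chapters 4--6]{D2} and \cite{BD2}. No reducible connection occurs, so it remains to list the possible limits.

All the spaces of marked solutions below have dimension at most $2$ before dividing by translations. A bubble lowers the dimension by $8$, and it releases only those markings whose neighbourhoods contain it. These are at most two markings on surfaces, of codimension $2$ each, or a single marking of codimension at most $4$. So there is no bubbling. A constant trajectory carries no marking, since there are finitely many critical points and the $\delta_i$ and $y_0$ have dimension less than $4$. Hence every limit is a broken trajectory, with the markings distributed among its non-constant pieces.

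Now count the ends of the one-dimensional spaces. Multiplication in $R$ accounts for the distribution of the markings on the $\Sigma_i$, and we obtain the relations for $d$, $u$ and $\Phi$. For the space defining $H$ there are two kinds of end. If the marking on $\gamma$ stays on $W$, we get $dH+Hd$. If it leaves on a trajectory at one of the two ends of $W$, we translate it to level $0$ and get $u\Phi$ or $\Phi u$.

Next stretch the neck of $X$. In \eqref{eqn:a}, put the $j$ points on $\RR\times\{y_0\}$ at levels which move apart as the neck grows. In the $i$-th term of \eqref{eqn:b} and \eqref{eqn:c}, the factor $t_i$ removes $\Sigma_i$ from $e$. There we insert $\delta_i$ at level $0$, using the sections chosen for $\Sigma_i$.

An isolated marked solution on $X$ converges to a cyclic chain, made of an instanton on $W$ and some trajectories. Every trajectory must carry one of the markings at a fixed level. Otherwise it could be translated, and its marked space would have positive dimension. Conversely, each such chain of isolated solutions can be glued. Because $Y$ is non-separating, the stabilizer $\{\pm1\}$ gives two gluings. They differ by the real line bundle dual to $Y$, whose effect on orientations is independent of the solution. This produces the constant $\varepsilon$. Closing up a chain at a critical point contributes the sign of its parity, as in the self-gluing formulas of \cite{RS,KM2}. This proves \eqref{eqn:a}.

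Work modulo $t_i$, and let $P_i$ count trajectories with a marking on $\{0\}\times\delta_i$. Let $Q_i$ count those which also have a marking on $\RR\times\{y_0\}$. The chains in \eqref{eqn:b} contribute $\str(P_i\Phi)$.

In \eqref{eqn:c}, the marking on $\gamma$ lies either on the trajectory or on $W$. We orient the spaces so that $Q_i$ and $H$ are the homotopies obtained by moving the point in the direction of $\gamma$. Thus $dQ_i-Q_id=uP_i-P_iu$. By the Koszul sign rule, the homotopy for the composite $P_i\Phi$ is $Q_i\Phi-P_iH$, and the chains contribute its supertrace.

Finally we translate. A trajectory modulo translation with a marking on $\RR\times\delta_i$ is the same as a trajectory with that marking at level $0$. Likewise, in the space defining $Q_i$ we may put the marking on $\RR\times\{y_0\}$ at level $0$ and let the other one move. Therefore
$$
(P_i,Q_i)=\pm(\partial d/\partial t_i,\ \partial u/\partial t_i).
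$$
The sign is common to both entries and independent of $i$. It comes from exchanging the translation parameter with the $\RR$-coordinate of the marking on $\RR\times\delta_i$. (Accordingly, the relation between $P_i$ and $Q_i$ is the derivative of $du=ud$.) Multiplying by $t_i$ and summing gives \eqref{eqn:b} and \eqref{eqn:c}.
\end{proof}

\noindent{\em Proof of theorem \ref{thm:simple}.}
By linearity we may take $a\in H^1(X;\ZZ)$ primitive and $h$ integral. For (i), any such $a$ will do.

\step{1} We may assume that $a$ is dual to a hypersurface $Y$ as in proposition \ref{prop:trace}.

Let $Y_0$ be a connected hypersurface dual to $a$. By Novikov additivity its complement has signature $\sigma>0$. So the complement contains a connected surface of square $k>0$. Blowing up $k$ points on this surface gives a surface $S$ of square zero, disjoint from $Y_0$. Adding one exceptional class to $w$ if necessary, we make $w\cdot S$ odd.

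Join $Y_0$ by a tube to the boundary $S\times S^1$ of a neighbourhood of $S$. The result $Y$ is connected and dual to $a$. It contains a copy of $S$, so $w$ is admissible on $Y$. Blow up one more point, away from $Y$, and add its exceptional class to $w$. By \eqref{eqn:blow}, the conclusions for the new manifold and the new $w$ imply those for the original ones. The signature plays no further role.

\step{2} The conclusions hold in this situation.

If $\varepsilon=0$ they follow at once from proposition \ref{prop:trace}, so assume $\varepsilon\neq0$. Fix another integral class $h_1\in H_2(X)$, and a monomial $b$ in points and loops of $W$. Take $M=2m$. Let $\Sigma_1,\ldots,\Sigma_m$ represent $h$, and let the remaining surfaces represent $h_1$. The elements
$$
T=t_1+\cdots+t_m,\qquad T_1=t_{m+1}+\cdots+t_{2m}
$$
generate a subring $\QQ[T,T_1]/(T^{m+1},T_1^{m+1})$ of $R$, and $e=e^{Th+T_1h_1}$. For $i\leq m$, the class of $\delta_i$ is $\pm\delta$, with a sign independent of $i$.

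By \eqref{eqn:a} and theorem \ref{thm:munoz}, $\str(u^j(u^2-4)^N\Phi)=0$ for all $j$. So lemma \ref{lem:alg} applies. Together with proposition \ref{prop:trace}, it shows that each of the power series
$$
D^w_X((x^2-4)b\,e^{Th+T_1h_1}),\qquad
T\,D^w_X(\delta b\,e^{Th+T_1h_1}),\qquad
T\,D^w_X(\gamma\delta b\,e^{Th+T_1h_1})
$$
has its $c$-th power in the ideal $(T^{m+1},T_1^{m+1})$. Neither $r$ nor $N$ depends on $m$, so $c$ does not either. Letting $m\to\infty$, we see that the three series vanish.

The powers of the classes $h_1$ span $\Sym^*H_2(X)$, so the first series gives (i). The loops of $W$ span the kernel of $a$ in $H_1(X)$, and $\gamma$ spans a complement. Hence the other two series give (ii). \hfill$\Box$

\section{Symplectic manifolds}\label{sec:sympl}

We begin with the leading term of the invariants of a Lefschetz fibration.

\begin{lem}\label{lem:top}
Let $\hat X\to S^2$ be a Lefschetz fibration with $b^+(\hat X)>1$ and fibre $F$ of genus $g\geq2$. Suppose that the vanishing cycles are non-separating, and let $w$ be the class of a section. The functional $P\mapsto D^w_{\hat X}(P(F,x))$ on $\CC[F,x]$ is a finite sum of functionals supported at points. The summand at $(2g-2,2)$ is a non-zero multiple of evaluation at that point.
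\end{lem}

\begin{proof}
Write
$$
\hat X=(F\times D^2)\cup W_1\cup\cdots\cup W_l\cup(F\times D^2),
$$
where $W_j$ is a cobordism between mapping tori $Y_{j-1}$ and $Y_j$. It is the trace of $(-1)$-surgery on a vanishing cycle $c_j$, which we take disjoint from the section. By the gluing theorem, the functional factors through the action of $\CC[F,x]$ on $I(F\times S^1)_w$. This gives the first assertion.

Let $V_j\subset I(Y_j)_w$ be the generalized eigenspace of $(2g-2,2)$. In the $0$-surgery on $c_j$, the fibre is homologous to a connected surface of genus $g-1$, obtained by compressing along $c_j$. By (F1), $2g-2$ is not an eigenvalue of $F$ on the Floer homology of this $0$-surgery. By (F3), $W_j$ therefore induces an isomorphism $V_{j-1}\to V_j$. The spaces $V_0$ and $V_l$ are lines by (F1).

We claim that the relative invariant $\phi$ of $F\times D^2$ has non-zero component in $V_0$. Consider the automorphism which multiplies elements of degree $k$ by $e^{\pi\ima k/4}$. It rescales $\phi$, and it permutes the generalized eigenspaces of the four points $(\ima^j(2g-2),(-1)^j2)$ cyclically. So if the claim failed, $\phi$ would have no component at any of these points. But $\phi$ maps to the unit of $HF_g$, and one of the four points occurs in \eqref{eqn:points}. This proves the claim.

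The same holds for the other copy of $F\times D^2$. The pairing between the Floer homologies of $Y_l$ and $-Y_l$ is perfect and compatible with $F$ and $x$, so it is non-zero on the two lines. Hence the summand at $(2g-2,2)$ is as stated.
\end{proof}

\begin{prop}\label{prop:series}
Let $(X,\omega)$ be a symplectic $4$-manifold with $b_1>0$ and $\sigma>1$. Suppose that $[\omega]$ comes from $h\in H^2(X;\ZZ)$. Then
$$
\DD^0_X(th)=e^{t^2h^2/2}\sum_{|j|\leq K\cdot h,\ \ j\equiv K\cdot h\ (2)}a_je^{jt},
$$
where the $a_j$ are constants and $a_{K\cdot h}\neq0$.
\end{prop}

\begin{proof}
Note that $b^+\geq\sigma>1$, so theorem \ref{thm:simple} applies to $X$. By Donaldson's theorem \cite{D1}, $X$ has Lefschetz pencils with fibres dual to $kh$ for large $k$. By Smith \cite{Sm}, we may choose one whose fibres are all irreducible. Blow up its $\nu=k^2h^2$ base points. We get a fibration $\hat X\to S^2$ as in lemma \ref{lem:top}, with sections $E_1,\ldots,E_\nu$ and
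$$
F=kh-\sum E_i,\qquad 2g-2=\nu+kK\cdot h .
$$
Put $w=E_1$.

\step{1} We have $\DD^w_{\hat X}(sF)=\sum_{|r|\leq g-1}c_re^{2rs}$, with constants $c_r$ and $c_{g-1}\neq0$.

Let $\theta=\sum\gamma_i\gamma_{g+i}\in\A(F)$, where $\{\gamma_i\}$ is a symplectic basis of $H_1(F)$. Its image in $\Lambda^2H_1(\hat X)=\Lambda^2H_1(X)$ is the bivector $(a,a')\mapsto k\langle a\cup a'\cup h,[X]\rangle$. This lies in the second exterior power of the space of classes dual to $H^1(X)\cup h$. So theorem \ref{thm:simple} and \eqref{eqn:blow} show that both $D^w_{\hat X}$ and $D^{w+F}_{\hat X}$ vanish on
\begin{equation}\label{eqn:ideal}
(x^2-4)\,\CC[F,x]+\theta\,\CC[F,x,\theta].
\end{equation}

Let $P\in\CC[F,x]$ vanish at the points \eqref{eqn:points}. By (F2), $P$ lies in the sum of $J$ and the ideal of $\A(F)$ generated by $x^2-4$ and $H_1(F)$. By Zariski density, $J$ is invariant under $\mathrm{Sp}(2g,\CC)$. Project onto the invariant subalgebra, which is $\CC[F,x,\theta]$. We find that $P$ is the sum of an element of $J$ and an element of \eqref{eqn:ideal}.

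Hence $D^w_{\hat X}+D^{w+F}_{\hat X}$, restricted to $\CC[F,x]$, is a linear combination of evaluations at the points \eqref{eqn:points}. The two summands are supported in degrees which differ by $4$ modulo $8$. So $D^w_{\hat X}$ is a combination of evaluations at these points and at their images under the powers of $(F,x)\mapsto(\ima F,-x)$. The factor $1+\frac x2$ retains only the points $(2r,2)$ with $|r|\leq g-1$. Lemma \ref{lem:top} gives $c_{g-1}\neq0$.

\step{2} We pass from $\hat X$ to $X$.

Put $G(t)=e^{-t^2h^2/2}\,\DD^0_X(th)$. By theorem \ref{thm:simple}(i), the polynomials of theorem \ref{thm:munoz} do not depend on $\lambda$. The terms containing $e^{-2\lambda}$ therefore drop out of $\DD^0_X$, and
$$
G(t)=\sum_jA_j(t)e^{jt}.
$$
This is a finite sum with polynomial coefficients, over integers $j\equiv h^2\equiv K\cdot h\pmod2$.

By \eqref{eqn:blow} and theorem \ref{thm:simple}(i),
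$$
\pm\,G(ks)\,\sinh s\,\cosh^{\nu-1}s=\DD^w_{\hat X}(sF)=\sum_{|r|\leq g-1}c_re^{2rs}.
$$
This is an identity in the integral domain $\CC[s,e^{\pm s}]$. Comparing degrees in $s$ shows that the $A_j$ are constants. Comparing the extreme powers of $e^s$ shows that $k|j|+\nu\leq2g-2$ whenever $A_j\neq0$, and that equality is attained by the largest such $j$. As $2g-2=\nu+kK\cdot h$, this is the assertion.
\end{proof}

\noindent{\em Proof of theorem \ref{thm:ineq}.}
If $\chi+\sigma\geq0$, the inequality follows from \eqref{eqn:TL}. So assume $\chi+\sigma<0$. Since $X$ is almost complex, $\chi+\sigma$ is a multiple of $4$. Then $b_1>b^++1$, and \eqref{eqn:TL} gives $\sigma\geq-2(\chi+\sigma)\geq8$.

Let $X'\to X$ be a finite cover on which $[\omega]$ pulls back to $nh$, with $h$ integral. Since $b_1>0$, we can pass to further cyclic covers and make the degree $m$ as large as we like. The manifold $X'$ has $b_1>0$ and $\sigma>1$. It carries a symplectic form in the class $h$, whose canonical class $K'$ satisfies
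$$
K'\cdot h=\frac mn\,K\cdot[\omega].
$$

By proposition \ref{prop:series}, $\DD^0_{X'}(th)$ is a Gaussian times a non-zero linear combination of at most $K'\cdot h+1$ distinct exponentials. By Vandermonde's determinant, it vanishes at $t=0$ to order at most $K'\cdot h$.

On the other hand, the coefficient of $t^l$ involves only $D^0_{X'}(h^l)$ and $D^0_{X'}(xh^l)$. By lemma \ref{lem:energy}, both vanish if $2l+4<-\frac32m(\chi+\sigma)$. Therefore
$$
-\frac34\,m(\chi+\sigma)-2\leq\frac mn\,K\cdot[\omega].
$$
Divide by $m$ and let $m\to\infty$ to get the inequality of the theorem. If $3n>K\cdot[\omega]$, it says that $\chi+\sigma>-4$, and so $\chi+\sigma\geq0$. \hfill$\Box$

\medskip
\noindent{\em Proof of theorem \ref{thm:sharp}.}
In case (b) we replace $X$ by the given cover, which does not change the sign of $\chi+\sigma$. In both cases $[\omega]$ now lies in a rational subspace of $H^2(X;\RR)$ whose elements vanish on $\pi_2(X)$. In case (a), this is the image of $H^2(\pi_1(X);\RR)$, by Hopf's exact sequence. In case (b), it is the span of the products of one-dimensional classes.

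Non-degeneracy is an open condition, so we can perturb and rescale $\omega$ while keeping its class in this subspace. In case (a), we arrange that $[\omega]$ comes from a class $\alpha\in H^2(\pi_1(X);\ZZ)$. In case (b), we arrange that it is a sum of products of integral classes. As $X$ contains no sphere of positive area, it is minimal and neither rational nor ruled.

Let $n\geq1$. In case (a), the reduction of $\alpha$ modulo $n$ vanishes on a subgroup of finite index, and there $\alpha$ is divisible by $n$. In case (b), take the cover defined by $\pi_1(X)\to H_1(X;\ZZ/n\ZZ)$. Every class of $H^1(X;\ZZ)$ becomes divisible by $n$ on this cover, so $[\omega]$ becomes divisible by $n^2$. In both cases $[\omega]$ is virtually divisible by every $n$, and theorem \ref{thm:ineq} gives $\chi+\sigma\geq0$. \hfill$\Box$

\medskip
Corollary \ref{cor:gompf} follows from the identity $\chi=3(\chi+\sigma)-K^2$.

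\begin{thebibliography}{MMP}

\bibitem[BS]{BS} J. A. Baldwin and S. Sivek, Naturality in sutured monopole and instanton homology, {\em J. Differential Geom.} {\bf 100} (2015).

\bibitem[Ba]{Ba} S. Bauer, Almost complex 4-manifolds with vanishing first Chern class, {\em J. Differential Geom.} {\bf 79} (2008).

\bibitem[BD1]{BD1} P. J. Braam and S. K. Donaldson, Floer's work on instanton homology, knots and surgery, in {\em The Floer memorial volume}, Birkh\"auser, 1995.

\bibitem[BD2]{BD2} P. J. Braam and S. K. Donaldson, Fukaya--Floer homology and gluing formulae for polynomial invariants, in {\em The Floer memorial volume}, Birkh\"auser, 1995.

\bibitem[D1]{D1} S. K. Donaldson, Lefschetz pencils on symplectic manifolds, {\em J. Differential Geom.} {\bf 53} (1999).

\bibitem[D2]{D2} S. K. Donaldson, {\em Floer homology groups in Yang--Mills theory}, Cambridge Univ. Press, 2002.

\bibitem[FS]{FS} R. Fintushel and R. J. Stern, The blowup formula for Donaldson invariants, {\em Ann. of Math.} {\bf 143} (1996).

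\bibitem[Fr]{Fr} K. A. Fr\o yshov, Equivariant aspects of Yang--Mills Floer theory, {\em Topology} {\bf 41} (2002).

\bibitem[Go]{Go} R. E. Gompf, A new construction of symplectic manifolds, {\em Ann. of Math.} {\bf 142} (1995).

\bibitem[GL]{GL} M. Green and R. Lazarsfeld, Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville, {\em Invent. Math.} {\bf 90} (1987).

\bibitem[GJZ]{GJZ} F. Grunewald, A. Jaikin-Zapirain and P. A. Zalesskii, Cohomological goodness and the profinite completion of Bianchi groups, {\em Duke Math. J.} {\bf 144} (2008).

\bibitem[Ka]{Ka} I. Kaplansky, {\em An introduction to differential algebra}, Hermann, 1957.

\bibitem[KM1]{KM1} P. B. Kronheimer and T. S. Mrowka, Embedded surfaces and the structure of Donaldson's polynomial invariants, {\em J. Differential Geom.} {\bf 41} (1995).

\bibitem[KM2]{KM2} P. B. Kronheimer and T. S. Mrowka, Knots, sutures, and excision, {\em J. Differential Geom.} {\bf 84} (2010).

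\bibitem[LR]{LR} A. S. Levine and D. Ruberman, Heegaard Floer invariants in codimension one, {\em Trans. Amer. Math. Soc.} {\bf 371} (2019).

\bibitem[Li]{Li} T.-J. Li, Quaternionic bundles and Betti numbers of symplectic 4-manifolds with Kodaira dimension zero, {\em Int. Math. Res. Not.} (2006).

\bibitem[Liu]{Liu} A.-K. Liu, Some new applications of general wall crossing formula, Gompf's conjecture and its applications, {\em Math. Res. Lett.} {\bf 3} (1996).

\bibitem[MMP]{MMP} M. Mari\~no, G. Moore and G. Peradze, Four-manifold geography and superconformal symmetry, {\em Math. Res. Lett.} {\bf 6} (1999).

\bibitem[M1]{M1} V. Mu\~noz, Ring structure of the Floer cohomology of $\Sigma\times S^1$, {\em Topology} {\bf 38} (1999).

\bibitem[M2]{M2} V. Mu\~noz, Fukaya--Floer homology of $\Sigma\times S^1$ and applications, {\em J. Differential Geom.} {\bf 53} (1999). Theorem numbers as quoted in \cite{M3}.

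\bibitem[M3]{M3} V. Mu\~noz, Basic classes for four-manifolds not of simple type, arXiv:math/9811089.

\bibitem[Pa]{Pa} R. Pardini, The Severi inequality $K^2\geq4\chi$ for surfaces of maximal Albanese dimension, {\em Invent. Math.} {\bf 159} (2005).

\bibitem[RS]{RS} D. Ruberman and N. Saveliev, Rohlin's invariant and gauge theory II. Mapping tori, {\em Geom. Topol.} {\bf 8} (2004).

\bibitem[Sc]{Sc} C. Scaduto, Instantons and odd Khovanov homology, {\em J. Topol.} {\bf 8} (2015).

\bibitem[Se]{Se} J.-P. Serre, {\em Galois cohomology}, Springer, 1997.

\bibitem[Si]{Si} S. Sivek, Donaldson invariants of symplectic manifolds, {\em Int. Math. Res. Not.} (2015).

\bibitem[Sm]{Sm} I. Smith, Lefschetz pencils and divisors in moduli space, {\em Geom. Topol.} {\bf 5} (2001).

\bibitem[Ta]{Ta} C. H. Taubes, SW $\Rightarrow$ Gr: from the Seiberg--Witten equations to pseudo-holomorphic curves, {\em J. Amer. Math. Soc.} {\bf 9} (1996).

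\end{thebibliography}

\end{document}
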